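\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sl}{\mathbb S}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\scc}{\mathsf c}
\newcommand{\sT}{\mathsf T}
\newcommand{\co}{\operatorname{co}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Restriction estimates for arbitrary smooth surfaces in $\mathbb R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to the critical exponent, all $L^r\to L^p$ bounds for the Fourier extension operator of an arbitrary smooth surface in $\R^3$. We assume nothing about curvature, convexity or analyticity. Disjoint Knapp examples turn out to be the only obstruction. In particular, the operator maps $L^\infty$ to $L^p$ in the same open range in which the Fourier transform of the surface measure lies in $L^p$. The proof uses a decomposition into curved strips with three natural scales. It reduces the critical $L^3$ estimate, for either sign of the curvature, to the recent packet theorem for the paraboloid.
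\end{abstract}
\maketitle

\section{Introduction and main result}

Restriction theory describes how the shape of a surface limits the concentration of waves whose frequencies lie on it. Let $S\subset\R^3$ be a smooth embedded surface without boundary, not necessarily compact, with area measure $\sigma$. Put $e(t)=e^{2\pi it}$ and
\[
\E_Sg(z)=\int_Sg(\omega)e(z\cdot\omega)\,d\sigma(\omega).
\]
For $1\le r\le\infty$ and $1\le p<\infty$, we say that $\mathbf E(r,p)$ holds if, for every compact $X\subset S$,
\begin{equation}
\|\E_Sg\|_{L^p(\R^3)}\le C_X\|g\|_{L^r(\sigma)}\qquad\text{for all $g$ supported in $X$}.
\end{equation}
Stein's restriction problem, see \cite{St}, is to find these exponents.

For non-vanishing Gaussian curvature the expected range is $p>3$, $p\ge2r'$. Tomas \cite{To} and Stein obtained $p\geq4$ with $r=2$. For positive curvature the threshold was lowered by Bourgain \cite{Bo}, Tao \cite{Ta03}, Bourgain--Guth \cite{BG}, Guth \cite{Gu}, Wang \cite{Wa} and Wang--Wu \cite{WW}, among others. The preprints \cite{O1,O2} of OpenAI reach $p>3$. For negative curvature, Demeter--Wu \cite{DW} and Guo--Liu--Xi \cite{GLX} obtained $p>22/7$.

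What should one expect when the curvature vanishes? For $r=2$, Ikromov and M\"uller \cite{IM} found the sharp exponent for a class containing all analytic surfaces of finite type. For other $r$, the known results concern special families. Buschenhenke, M\"uller and Vargas \cite{BMV} treated surfaces modelled on $\xi_1^{m_1}+\xi_2^{m_2}$ for $p>10/3$, and found a necessary condition that no single Knapp example detects. See also Schwend--Stovall \cite{SS}. Li, Miao and Zheng \cite{LMZ}, whose paper is our starting point, went below the bilinear exponent: they proved a local $L^\infty\to L^p$ bound for $\xi_1^4+\xi_2^4$ when $p>3.3$. Further models appear in \cite{Ji,LWW,JW}, and estimates with affine surface measure in \cite{CKZ,Li,Sto}. We know of no earlier description of the range for a general surface.

A scaling argument suggests the answer. Suppose that $A\subset X$ has area $m$ and that its convex hull has volume $|\co A|\le V$. By John's theorem, $|\E_S1_A|\gtrsim m$ on a set of measure $\gtrsim1/V$. Take $N$ disjoint sets of this kind, and modulate their indicators so that the $N$ waves are far apart. Then $\mathbf E(r,p)$ forces
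\begin{equation}\label{pack}
N^{\frac1p-\frac1r}\,m^{\frac1{r'}}\le C_XV^{\frac1p}.
\end{equation}
We say that $\mathbf P(r,p)$ holds if, for every compact $X\subset S$, \eqref{pack} is true whenever $X$ contains $N$ disjoint measurable sets, each of area at least $m$ and with convex hull of volume at most $V$. For $r\le p$ this just says that $\sigma(X\cap B)\lesssim|B|^{r'/p}$ for all boxes $B$.

Our main result is that there is no other obstruction.

\begin{theorem}\label{main}
For every smooth surface $S\subset\R^3$, $1\le r\le\infty$ and $1\le p<\tilde p<\infty$,
\[
\mathbf E(r,p)\ \Longrightarrow\ \mathbf P(r,p)\ \Longrightarrow\ \mathbf E(r,\tilde p).
\]
\end{theorem}

Stein's conjecture for the sphere says that bounded data behave no worse than the constant function. This is true for every surface.

\begin{theorem}\label{const}
Let $\varrho\ge0$ be continuous and compactly supported on a smooth surface $S\subset\R^3$. If $\E_S\varrho\in L^p(\R^3)$, then $\mathbf E(\infty,\tilde p)$ holds on $\{\varrho>0\}$ for every $\tilde p>p$. In particular, if $S$ is closed, then
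\[
\inf\{p:\ \E_S\text{ maps }L^\infty\text{ to }L^p\}=\inf\{p:\ \widehat\sigma\in L^p\}.
\]
\end{theorem}

\begin{remark}
Take the graph of $\xi_1^{m_1}\pm\xi_2^{m_2}$, with integers $m_i\geq2$. For a smooth product cutoff, van der Corput's lemma gives $\E_S\varrho\in L^p$ whenever
\[
\sum_{i=1}^2\min\Big\{\frac{p-1}{m_i},\frac p2-1\Big\}>1 .
\]
By Theorem \ref{const}, $\mathbf E(\infty,p)$ holds in this range. For $m_1=m_2=m\ge4$ it is $p>(m+2)/2$, the threshold given by the scaling analysis in \cite{LMZ}.
\end{remark}

\begin{remark}
We do not decide the critical exponent itself. Besides classical results, we use two theorems from the recent preprints \cite{O1,O2,O3}. They are stated as Theorems \ref{packet} and \ref{nik} below, and they enter only in the $L^3$ estimate of Section 4.
\end{remark}

{\bf Outline of the proof of Theorem \ref{main}:} On a ball of radius $R$ we may replace $S$ by a polynomial graph. We cut this graph into $O(\log^3R)$ curved strips. At decreasing scales, each strip resembles a space curve, then a cylinder or cone, then a surface with non-vanishing curvature. The three regimes provide three packings by Knapp examples. They match three diagonal estimates, in $L^7$, $L^4$ and $L^3$, and interpolation gives all other exponents.

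The $L^3$ estimate is the hard one. It must be uniform as the curvature degenerates, and the curvature may be negative. We follow a square function through boundedly many scales. At each scale, the part not controlled by a trilinear estimate or by induction is carried by planks that hardly cross. Averaging along these planks freezes one frequency variable and leaves arcs of parabolas. Unlike a saddle, such an arc can be moved onto the elliptic paraboloid, after complex conjugation if necessary.

Section 2 constructs the strips and their packings. Section 3 proves the theorems, apart from the $L^3$ estimate, which occupies Section 4.

{\bf Notations:} For a function $\phi$ of two variables we write
\[
\Gamma(\xi)=(\xi,-\phi(\xi)),\qquad \Delta=\det D^2\phi,\qquad \E g(x,t)=\int g(\xi)e(x\cdot\xi-t\phi(\xi))\,d\xi ,
\]
and $\Sl_R=\R^2\times[-R,R]$. We write $X\lesssim Y$ for $X\le CY$, and $X\lessapprox Y$ if $X\le C_\eta R^\eta Y$ for every $\eta>0$. Constants may depend on exponents, degree bounds and small parameters $\varepsilon,\eta$. An \emph{exponent} denoted by $C$ never depends on $\varepsilon$ or $\eta$. We assume throughout that $R$ is large.

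For a symmetric convex body $U\subset\R^3$, let $w_U(z)=|U|^{-1}(1+\|z\|_U)^{-n}$, where $n$ is large and may decrease boundedly many times. We write $w_r$ when $U$ is a ball of radius $r$. We use two standard facts. If $\widehat F$ is supported in a translate of a fixed multiple of the polar of $U$, then $\sup_{z+U}|F|^2\lesssim|F|^2*w_U(z)$. If each $r^{-1}$-ball meets $O(1)$ of the supports of the $\widehat F_j$, then $|\sum F_j|^2*w_r\lesssim\sum|F_j|^2*w_r$ (local orthogonality).

\section{Preliminaries and a decomposition adapted to the surface}

\subsection{The second fundamental form along a curve}
Given $\gamma$, put $\Phi(s,u)=\phi(s,\gamma(s)+u)$. In the frame $(1,\gamma'),(0,1)$, the Hessian of $\phi$ has entries
\[
\sa=\Phi_{ss}-\gamma''\Phi_u,\qquad \sbb=\Phi_{su},\qquad \scc=\Phi_{uu},
\]
so $\Delta=\sa\scc-\sbb^2$. The curves $u=\text{const}$ on the graph have torsion determinant $\sT=\gamma''\Phi_{sss}-\gamma'''\Phi_{ss}$, up to sign. These quantities do not change when an affine function is added to $\phi$. Differentiation gives
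\begin{equation}\label{cod}
\begin{gathered}
\sbb_u=\scc_s,\qquad \sa_u=\sbb_s-\gamma''\scc,\\
\sT=\gamma''\sa_s-\gamma'''\sa+(\gamma'')^2\sbb,\qquad \sT_u=\gamma''\sbb_{ss}-\gamma'''\sbb_s .
\end{gathered}
\end{equation}

\subsection{A decomposition into curved strips}
Call a function a \emph{unit} on a set if it vanishes identically there, or if the ratio of any two of its values is within $1/10$ of $1$. Fix a large absolute constant $L$. A \emph{chart} for $\phi$ is a set that, after translating and dilating the two coordinates, has the form
\[
\Omega=\{(s,\gamma(s)+u):\ |s|,|u|\le1\},
\]
with the following properties. The functions $\gamma$ and $\Phi$ are algebraic of bounded degree, real for real arguments, and holomorphic for $|s|,|u|<L$. On this polydisc,
\[
\gamma'',\quad\scc,\quad\Delta,\quad\sa(s,0),\quad\sbb(s,0),\quad\sT(s,0)\qquad\text{are units.}
\]
The next lemma is a variant of Yomdin's analytic parametrization \cite{Yo}.

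\begin{lemma}\label{charts}
Let $Q\not\equiv0$ be a polynomial of bounded degree in three variables, and fix $n\ge1$. Outside a set of measure $O(R^{-n})$, the square $[0,1]^2$ is covered by $O(\log^3R)$ sets $\Omega\subset[-2,2]^2$ with the following property. Every real-analytic germ solving $Q(\xi,\phi(\xi))=0$ at a point of $\Omega$ continues to a function for which $\Omega$ is a chart.
\end{lemma}

\begin{proof}
A non-constant algebraic function $f$ of bounded degree has bounded valence. If it is holomorphic and zero-free in the unit disc, then $f(z)/f(0)=1+O(|z|)$ for $|z|\le1/2$; see \cite[Ch.~5]{Ha}. Applying this in each variable, we see that such a function is a unit once it is zero-free on a polydisc larger by a constant factor. Fix $L'\gg L$.

By elimination, there is a real square-free polynomial $P(\xi)$ of bounded degree, divisible by $\xi_2$, with this property: off the complex zeros of $P$, every solution $\phi$ is holomorphic, and $\phi_{22}$ and $\Delta$ have no zeros unless they vanish identically. Let $y_j(\xi_1)$ be the roots of $P$ in $\xi_2$. Away from $O(1)$ complex points, the leading coefficient is nonzero and the roots are holomorphic and distinct. Apart from $O(1)$ intervals of length $R^{-n}$, cover $[0,1]$ by $O(\log R)$ intervals $|\xi_1-x_0|\le\ell$ that are very short compared with $1$ and with their distance from those points. Each $y_j-y_k$ then varies by at most one percent on the disc $|\xi_1-x_0|<L'\ell$.

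Take $\xi\in[0,1]^2$ over such an interval. Let $y_j(\xi_1)$ be a root nearest to $\xi_2$, at distance $\delta\le1$. We discard the points with $\delta<R^{-n}$. Choose a dyadic $\beta\sim\delta/L'$ with $\beta\le\delta/(4L')$, and put
\[
\gamma=\tfrac12(y_j+y_j^*)+l\beta .
\]
Here $y_j^*$ is the conjugate root, and the integer $l=O(L')$ is chosen so that $|\xi_2-\gamma(\xi_1)|\le\beta$. At $\xi_1$, both $|y_j-y_k|$ and $|y_j^*-y_k|$ are at most $2|\xi_2-y_k|$. Hence $\gamma-y_k$ varies on the disc by at most $|\xi_2-y_k(\xi_1)|/10$, and $|\gamma-y_k|\ge\delta/2>L'\beta$ there. So $P$ has no zeros in the $L'$-fold complex enlargement of the strip of half-width $\beta$ around $\gamma$. The root $y_k=0$ shows that the real strip lies in $[-2,2]^2$.

We obtain $O(\log^2R)$ strips. Every solution continues to their simply connected enlargements, and $\scc$ and $\Delta$ are units. The other four functions depend only on $s$ and are algebraic. One more Whitney decomposition in $s$ makes them units for each of the $O(1)$ solutions.
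\end{proof}

\subsection{The three scales of a chart}
Fix a chart in normalized coordinates. Let $G,a,b,c$ be the moduli of $\gamma'',\sa,\sbb,\scc$ at $(0,0)$, and set
\[
\rho_0=\min\{1,G^{-1/2}\},\qquad h=a+b\rho_0^{-1}+c\rho_0^{-2},\qquad h_1=h+|\sT(0,0)| .
\]
Call a function $\psi$ \emph{regular} if it is real for real arguments and holomorphic on the polydisc $|v_1|,|v_2|<4$, where $|D^2\psi|\sim1$ and $\det D^2\psi$ is a unit.

\begin{lemma}\label{geom}
\textup{(a)} The part of $\Omega$ with $|s-s_0|\le\rho_0$ is carried into $[-2,2]^2$ by an affine map of Jacobian $\rho_0^{-1}$. In the new coordinates $|D^2\phi|\sim\rho_0^2h$, and $\phi/(\rho_0^2h)$ is regular if $h>0$.

\textup{(b)} If $G\ge1$, then $Gc\lesssim L^{-1/2}h$, and $|\sT(s,u)-\sT(s,0)|\lesssim h_1/L$ for $|s|,|u|\le20$.
\end{lemma}

\begin{proof}
Constants in this proof are independent of $L$. By \eqref{cod} and Cauchy's estimates, for $|s|<L/4$ and $|u|<L$,
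\begin{equation}\label{var}
\sbb=\sbb(s,0)+O\Big(\frac{c|u|}L\Big),\qquad
\sa=\sa(s,0)-\gamma''\int_0^u\scc+O\Big(\frac{(b+c)|u|}L\Big).
\end{equation}
Thus $|\sa|+|\sbb|\rho_0^{-1}+|\scc|\rho_0^{-2}\sim h$ for $|s|,|u|\le20$. Use the coordinates $(s-s_0)/\rho_0$ and $\xi_2-\gamma(s_0)-\gamma'(s_0)(s-s_0)$. Up to a bounded shear, the Hessian then has entries $\rho_0^2\sa,\rho_0\sbb,\scc$. This gives (a).

Let $G\ge1$ and $c\ne0$. Since $\Delta$ and $\scc$ are units, $\sa=(\Delta+\sbb^2)/\scc$ is $O(a+b^2/c+c)$ at $(0,L/2)$. Comparison with \eqref{var} yields $GcL\lesssim a+b^2/c$. This is the first claim of (b). Next, \eqref{cod} gives
\begin{equation}\label{tor}
|\sT(0,0)|\lesssim Ga+G^2b,\qquad G^2b\lesssim|\sT(0,0)|+Ga .
\end{equation}
Hence $|\sT_u|\lesssim G(b+c)/L\lesssim h_1/L$.
\end{proof}

A \emph{separated $(N,m,V)$-packing} consists of sets $A_1,\dots,A_N\subset\R^2$ with $|A_j|\ge m$ and $|\co\Gamma(A_j)|\le V$, which lie in parallelograms whose doubles are disjoint. Suppose that $h>0$. Note that $|\Delta|^{1/2}\lesssim h\rho_0$, and that $h_1\rho_0^3\lesssim h$ by \eqref{tor}. We put
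\[
\rho_1=(h/h_1)^{1/3}\gtrsim\rho_0,\qquad \rho_2=|\Delta(0,0)|^{1/2}h^{-1}+R^{-3}\rho_0\lesssim\rho_0 .
\]

\begin{lemma}\label{three}
The chart contains separated packings with $N\sim1/m$ and with $(m,V)$ comparable to each of
\[
(m_1,V_1)=(1,h_1),\qquad(m_2,V_2)=(\rho_1,h\rho_1^3),\qquad(m_3,V_3)=(\rho_2,h\rho_2^3).
\]
\end{lemma}

\begin{proof}
Let $A$ be the part of $\Omega$ over an interval of length $\rho\gtrsim\rho_0$. We claim that
\begin{equation}\label{hull}
|\co\Gamma(A)|\lesssim h\rho^3+h_1\rho^6 .
\end{equation}
This gives the first two packings. For $G\le1$ it follows from Lemma \ref{geom}(a). For $G\ge1$, subtract an affine function from $\phi$ so that $\Phi=\Phi_s=\Phi_{ss}=0$ at the centre of $A$. There $\Phi_u=-\sa/\gamma''$. Since $(\Phi_{ss}/\gamma'')_s=\sT/(\gamma'')^2$, we get on $A$
\[
|\Phi|\lesssim h_1\rho^3/G+a/G+b\rho+c .
\]
As $|\co A|\lesssim G\rho^3$, the volume is $O(h_1\rho^6+h\rho^3+Gb\rho^4)$. By \eqref{tor}, either $Gb\lesssim a$ or $G^2b\lesssim h_1$. In the second case $Gb\rho\lesssim(h_1\rho^3)^{1/3}h^{2/3}$. This proves \eqref{hull}.

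For the third packing, consider one piece from Lemma \ref{geom}(a), normalized so that $\phi$ is regular. With $\theta=\rho_2/\rho_0$, the Hessian determinant and its gradient are $O(\theta^2)$. After a rotation, $|\phi_{11}|\sim1$ on a small fixed disc about the origin. Write the curve $\phi_1=y$ as $\xi_1=X(y,\xi_2)$, and let $\phi^\flat(y,\xi_2)=\phi(X,\xi_2)-yX$. Then
\[
\phi^\flat_{22}=\frac{\det D^2\phi}{\phi_{11}}=O(\theta^2),\qquad X_{22}=-\partial_y\phi^\flat_{22}=O(\theta^2).
\]
So the curve is within $O(\theta^2)$ of a line. On a parallelogram of width $\sim\theta$ and length $\sim1$ around that line, $\phi$ is affine up to $O(\theta^2)$ and $\phi_1=y+O(\theta)$. Values of $y$ spaced $C\theta$ apart give $\sim1/\theta$ such parallelograms with disjoint doubles, each with hull volume $O(\theta^3)$. Now undo the normalization and collect the $\sim1/\rho_0$ pieces.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{const}}

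The first implication of Theorem \ref{main} was proved in the introduction. The rest follows from a uniform estimate for polynomials.

\begin{proposition}\label{poly}
Let $3\le p<\infty$, $2r'\le p$ and $M=4p+20$. Let $\phi$ be a polynomial with bounded degree and bounded coefficients. Suppose that $\Lambda\ge1$ and that
\[
N^{\frac1p-\frac1r}m^{\frac1{r'}}\le\Lambda\,(V+R^{-M})^{\frac1p}
\]
for every separated packing in $[-2,2]^2$. Then $\|\E g\|_{L^p(B_R)}\lessapprox\Lambda\|g\|_r$ for all $g$ supported in $[0,1]^2$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{charts}. A set of area $O(R^{-2})$ contributes $O(R^{3/p-2/r'})=O(1)$ to the operator norm. So it suffices to treat one chart of area at least $R^{-2}$. As the chart lies in $[-2,2]^2$, we have $G\lesssim R^2$ and $\rho_0^2h\lesssim1$.

If $h<R^{-4p}$, a piece from Lemma \ref{geom}(a) has area $\gtrsim R^{-3}$ and hull volume $\lesssim R^{-4p}$. Then $\Lambda\gtrsim R$, and the estimate is trivial. Otherwise the volumes $V_i$ of Lemma \ref{three} exceed $R^{-M}$, also in the original coordinates.

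The operator norm on $\Sl_R$ and the quantities $m^{1/r'}V^{-1/p}$ scale in the same way under affine changes of $\xi$. We may therefore use normalized coordinates. We claim that, for $g$ supported in the chart,
\begin{align}
\|\E g\|_{L^3(\Sl_R)}^3&\lessapprox(h\rho_2)^{-1}\|g\|_3^3,\label{c3}\\
\|\E g\|_{L^4(\Sl_R)}^4&\lessapprox h^{-1}\|g\|_4^4,\label{c4}\\
\|\E g\|_{L^7(\Sl_R)}^7&\lessapprox h_1^{-1}\|g\|_7^7.\label{c7}
\end{align}
Assume these for now. The exponents with $r\le p$ and $2r'\le p$ fill the triangle with vertices $(\frac1r,\frac1p)=(1,0),(0,0),(\frac13,\frac13)$. Cut it into three triangles with common vertex $(1,0)$, whose other vertices are consecutive points of
\[
(0,0),\qquad(\tfrac17,\tfrac17),\qquad(\tfrac14,\tfrac14),\qquad(\tfrac13,\tfrac13).
\]
We have
\[
\frac{m_1^6}{V_1}=\frac{m_2^6}{V_2}=\frac1{h_1},\qquad\frac{m_2^3}{V_2}=\frac{m_3^3}{V_3}=\frac1h,\qquad\frac{m_3^2}{V_3}=\frac1{h\rho_2}.
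\]
So the claims and the trivial $L^\infty$ bounds give $\|\E\|_{L^r\to L^p(\Sl_R)}\lessapprox m_i^{1/r'}V_i^{-1/p}$ at the vertices of the $i$th triangle. By Riesz--Thorin this holds on the whole triangle, and the hypothesis with $N=1$ finishes the case $r\le p$.

If $r>p$, use H\"older's inequality and the diagonal bound. Since $N_i\sim1/m_i$, we have $m_i^{1/p'}V_i^{-1/p}\sim N_i^{1/p-1/r}m_i^{1/r'}V_i^{-1/p}$, and the hypothesis applies again.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{const}]
We may assume that $S$ is the graph $\Gamma$ of a smooth function, and we work on compact subsets of its domain.

\emph{Step 1: \eqref{pack} holds for separated packings.} In Theorem \ref{main} this is part of the hypothesis. In Theorem \ref{const} we take $r=\infty$ and $\mu=\varrho\sigma$. Since $\widehat\mu$ is bounded, we may assume $p\ge2$. Let $0\le\chi_j\le1$ be bumps equal to $1$ on the parallelograms of the packing and supported in their doubles. Interpolation between $L^2$ and $L^\infty$ gives
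\[
\sum_j\|\widehat{\chi_j\mu}\|_p^p\lesssim\|\widehat\mu\|_p^p .
\]
Test the positive measure $\chi_j\mu$ against a bump adapted to a box of volume $O(V)$ containing $\Gamma(A_j)$. This gives $m\lesssim V^{1/p}\|\widehat{\chi_j\mu}\|_p$, so $Nm^p\lesssim V$, as required.

Applied to small squares, \eqref{pack} shows that $p\ge3$, that $2r'\le p$, and that $S$ has finite order of contact with every plane.

\emph{Step 2: the local estimate.} Cut the domain into squares of side $R^{-\varepsilon}$ and rescale each to $[0,1]^2$. On $[-2,2]^2$, the rescaled function differs by $O(R^{-M})$ from its Taylor polynomial of degree $\lceil M/\varepsilon\rceil$. This changes hull volumes by $O(R^{-M})$. So Proposition \ref{poly} applies to the polynomial with $\Lambda=R^{O(\varepsilon)}$. On $B_R$ the error in the phase is removed by expanding its exponential in a power series. As $\varepsilon$ is arbitrary,
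\begin{equation}\label{local}
\|\E g\|_{L^p(B_R)}\lessapprox\|g\|_r .
\end{equation}

\emph{Step 3: removal of the loss.} We follow Tao \cite{Ta99}. Take $n$ balls $B(z_j,R)$ whose centres are $(nR)^{C_0}$-separated, with $C_0$ large. Let $\varphi$ be a Schwartz function with $|\varphi|\ge1$ on $B_1$ and $\widehat\varphi$ supported in $B_1$. Then
\[
\varphi(z/R)\,\E g(z_j+z)=\int_{|\lambda|\lesssim1}e(\lambda z_3/R)\,\E g_{j,\lambda}(z)\,d\lambda,
\]
where
\[
g_{j,\lambda}(\xi)=R^2\int\widehat\varphi\big(R\Gamma(\xi)-R\Gamma(\xi')+\lambda e_3\big)e(z_j\cdot\Gamma(\xi'))g(\xi')\,d\xi'.
\]
Finite type gives a power decay for oscillatory integrals with phase $z\cdot\Gamma$, with constant controlled by the $C^1$ norm of the amplitude \cite[Ch.~VIII]{St}. For fixed $\xi$ the $n$ kernels above are therefore almost orthogonal, and
\begin{equation}\label{bessel}
\sum_j|g_{j,\lambda}(\xi)|^2\lesssim R^2\int_{|\xi'-\xi|\le1/R}|g|^2 .
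\end{equation}
If $r\le p$, interpolate the $\ell^2L^2$ bound from \eqref{bessel} with the trivial $\ell^\infty L^s$ bounds, $1\le s\le\infty$. As $p\ge\max\{r,r'\}$, we get $\sum_j\|g_{j,\lambda}\|_r^p\lesssim\|g\|_r^p$. If $r>p$, use \eqref{bessel} with the $\ell^2$-valued extension of \eqref{local}, which holds by \cite[Theorem 1.f.14]{LT}. In both cases
\begin{equation}\label{sparse}
\sum_j\|\E g\|^p_{L^p(B(z_j,R))}\lessapprox\|g\|_r^p .
\end{equation}

Let $\|g\|_r=1$, and take $n$ unit cubes on each of which $\sup|\E g|>\lambda$. By the covering lemma of \cite{Ta99}, for any $k$ they are covered by $O(kn^{1/k})$ separated families of balls as above, of radius at most $n^{C_1^k}$. Apply \eqref{sparse} to these families and their translates, and use that $\E g$ is locally constant at unit scale. Taking $k$ large and then the loss in \eqref{sparse} small, we get $n\lambda^p\lesssim_\eta n^\eta$ for every $\eta>0$. Since $\E g$ is bounded, $\|\E g\|_{\tilde p}\lesssim1$ for every $\tilde p>p$.
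\end{proof}

It remains to verify the three claims. We have $h\rho_2\lesssim|\Delta|^{1/2}+R^{-2}$. If $|\Delta|\le R^{-2}$, then \eqref{c3} follows from Hausdorff--Young at each fixed $t$. Otherwise it is Theorem \ref{L3} below.

\subsection{The $L^4$ estimate}
Consider first a regular function. Cut its domain into $O(1)$ squares on each of which, after a rotation, $|\phi_{11}|\sim1$. Use Hausdorff--Young in $x_2$, Minkowski's inequality, and the planar restriction theorem \cite{Fe,Zy} for each fixed $\xi_2$. This gives $\|\E g\|_{L^4(\Sl_{R^C})}\lessapprox\|g\|_4$. Rescaling proves \eqref{c4} for $g$ supported over an $s$-interval of length $O(\rho_0)$.

Now let $G\ge1$, and write $g_I$ for the part of $g$ over an interval $I$. Make a Whitney decomposition of $(\E g)^2$ into products $\E g_I\,\E g_{I'}$, stopping at length $C\rho_0$. Products of a given length are almost orthogonal, and the shortest ones have just been treated. It is thus enough to show that
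\begin{equation}\label{whit}
\|\E g_I\,\E g_{I'}\|_2^2\lesssim h^{-1}\|g_I\|_4^2\|g_{I'}\|_4^2
\end{equation}
when the lengths of $I,I'$ and their distance are all $\sim\rho\ge C\rho_0$.

Let $\xi,\xi'$ have coordinates $(s,u),(s',u')$, with $s\in I$ and $s'\in I'$. For $y\in\{s,s'\}$ put $J(y)=(\nabla\phi(\xi')-\nabla\phi(\xi))\cdot(1,\gamma'(y))$. Integrating the Hessian along the path through $(s,0)$ and $(s',0)$, we find
\[
J(y)=\int_s^{s'}\Big[\sa(x,0)+(\gamma'(y)-\gamma'(x))\,\sbb(x,0)\Big]dx+O(b+G\rho c).
\]
The first term integrates to a quantity of size $a\rho$. The second gives size $Gb\rho^2$, with opposite signs for $y=s$ and $y=s'$. For one choice of $y$ there is no cancellation. By Lemma \ref{geom}(b) the error is $O(\rho_0h+L^{-1/2}\rho h)$, so for that choice $|J(y)|\gtrsim\rho h$ on the whole product.

Suppose that the choice is $y=s'$; the other case is symmetric. For fixed $u'$, the map $(s,u,s')\mapsto\Gamma(\xi)+\Gamma(\xi')$ has Jacobian $|J(s')|$. It has bounded multiplicity because it is algebraic. Plancherel's theorem, and then Minkowski's inequality in $u'$, bound the left side of \eqref{whit} by $C(\rho h)^{-1}\|g_I\|_2^2\|g_{I'}\|_2^2$. H\"older's inequality gives \eqref{whit}, and hence \eqref{c4}.

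\subsection{The $L^7$ estimate}
If $h_1\lesssim h$, interpolate \eqref{c4} with the $L^\infty$ bound. Otherwise $G\ge1$, and $|\sT|\sim h_1$ for complex $|s|\le20$ and $|u|\le1$ by Lemma \ref{geom}(b). Recall that $\gamma''$ is a unit and $(\Phi_{ss}/\gamma'')_s=\sT/(\gamma'')^2$. Hence each curve $u=\text{const}$ is the image, under an affine map of determinant $\sim h_1$, of a curve with bounded derivatives and torsion $\sim1$.

For such curves the extension operator maps $L^7$ to $L^p$ for every $p>7$, with uniform bounds, by Drury's theorem \cite{Dr}; see also \cite{BOS}. Minkowski's inequality in $u$ gives $\|\E g\|_p\lesssim h_1^{-1/p}\|g\|_7$. Interpolate with $\|\E g\|_{L^2(\Sl_R)}\lesssim R^{1/2}\|g\|_2$ and let $p\downarrow7$. Since $R^{-C}\le h_1\le R^C$, this proves \eqref{c7}.

\section{The $L^3$ estimate}

\begin{theorem}\label{L3}
Let $\phi$ be a polynomial with bounded degree and bounded coefficients. If $f$ is supported in $\{\xi\in[-2,2]^2:|\Delta(\xi)|\ge R^{-3}\}$, then
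\begin{equation}\label{aff}
\int_{\Sl_R}|\E f|^3\lessapprox\int|f|^3|\Delta|^{-1/2}.
\end{equation}
\end{theorem}

We call $\nabla\phi(\xi)$ the \emph{velocity} of $\xi$. Inequality \eqref{aff} is invariant under the affine maps of $\R^3$ that preserve vertical lines, apart from a change in the height of the slab. In this section $r$ denotes a radius. We fix a Schwartz function $\chi$ on $\R$ with $|\chi|\ge1$ on $[-1,1]$ and $\widehat\chi$ compactly supported.

\subsection{Kakeya-type and square function estimates}
Let $\varpi\ge0$ be smooth and supported in a square of side $D$, with $\sum_{n\in\mathbb Z^2}\varpi(\cdot-n)^2=1$. For dyadic $\delta$ and $(v,y)\in\delta\mathbb Z^2\times D^{-1}\delta\mathbb Z^2$, put
\[
\varphi_{v,y}(x,t)=\delta^{-2}\int\varpi\Big(\frac{\xi-v}\delta\Big)e\Big(\delta^{-2}\big((x-y)\cdot\xi-\tfrac t2|\xi|^2\big)\Big)d\xi .
\]
This packet is concentrated on the tube $T_{v,y}=\{0\le t\le1,\ |x-y-tv|\le\delta\}$.

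\begin{theorem}[OpenAI \cite{O1,O2}]\label{packet}
Let the coefficients $d_{v,y}$ vanish outside a fixed bounded set of labels. Suppose that
\[
\delta^2\sum_{v\in v_0+E,\ y\in y_0+E}|d_{v,y}|^2\le\lambda|E|
\]
for all $v_0,y_0$ and all centred ellipses $E$ with both semiaxes at least $\delta$. Then, for every $\eta>0$,
\begin{equation}\label{cap}
\int_{[0,1]^3}\Big|\sum d_{v,y}\varphi_{v,y}\Big|^3\lesssim_\eta\delta^{-\eta}\lambda^{1/2}\,\delta^2\sum|d_{v,y}|^2 .
\end{equation}
\end{theorem}

This is \cite[Theorem 6.4]{O1}, specialized as in \cite[Section 3]{O2}, with three routine changes. The phase there equals the paraboloid outside a small disc, and a Galilean shift moves our frequencies into that region. The weight there is area times a small power of the eccentricity, so our hypothesis is stronger. Finally, the conclusion there is a sum over lattice samples. The integral follows on expanding $\varpi(\xi-n)e(x\cdot\xi-\frac t2|\xi|^2)$, for bounded $(x,t)$, in a Fourier series in $\xi$.

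\begin{theorem}[OpenAI \cite{O3}, with Tao \cite{Ta99}]\label{nik}
The Nikodym maximal operator, which takes the largest average over unit $\delta$-tubes through a point, has norm $O_\eta(\delta^{-\eta})$ on $L^3(\R^3)$.
\end{theorem}

Here \cite{O3} proves the Kakeya maximal estimate, and \cite{Ta99} shows that it implies the Nikodym estimate. An average over a box is dominated by three successive averages over tubes. So, by duality, if $u_j\ge0$ and the bodies $U_j$ have dimensions between $R^{-C}$ and $R^C$, then
\begin{equation}\label{avg}
\Big\|\sum_ju_j*w_{U_j}\Big\|_{3/2}\lessapprox\Big\|\sum_ju_j\Big\|_{3/2}.
\end{equation}

Fix $T$ and a grid of time intervals $J=[t_J,t_J+T]$. A \emph{plank} over $J$ is given by $y,v\in\R^2$ and a symmetric convex body $E\subset\R^2$:
\[
U=\{(x,t):\ t\in J,\ x\in y+(t-t_J)v+TE\}.
\]
The plank $CU$ has body $CE$. We write $P\prec U$ if both lie over the same $J$, and
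\[
v_P+E_P\subset v_U+E_U,\qquad y_P+TE_P\subset y_U+TE_U .
\]
This implies $E_P\subset E_U$ and $P\subset2U$. Given coefficients $c_P\ge0$, the mass of a family $\PP$ is $\mu(\PP)=\sum_{P\in\PP}c_P|P|$. The selection in the next lemma is the maximal density factoring of Wang--Zahl \cite{WZ} and Guth--Wang--Zahl \cite{GWZ}; compare also \cite[Section 4]{O2}.

\begin{lemma}\label{factor}
Let $\PP$ be a family of at most $R^C$ planks in a ball of radius $R^CT$, with bounded velocities and with $B_{R^{-C}}\subset E_P\subset B_1$. Fix a small $\eta>0$. There are $\lambda\geq0$, planks $U$ whose bodies all have dimensions $\sim a\times b$ with $a\ge b$, and disjoint groups $\PP_U\subset\{P\in\PP:P\prec U\}$ with union $\PP'$, such that
\begin{align}
\mu(\PP_U)&\sim\lambda|U|,\label{f1}\\
\mu\{P\in\PP':P\prec W\}&\lesssim\lambda|W|(|W|/|U|)^\eta\quad\text{for all planks }W,\label{f2}\\
\int\Big(\sum_{P\in\PP}c_P1_P\Big)^{3/2}&\lesssim R^{C\eta}\sum_U\lambda^{3/2}|U|.\label{f3}
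\end{align}
\end{lemma}

\begin{proof}
Take $T=1$. We first show that if $\mu\{P\prec W\}\le\lambda|W|$ for all $W$, then
\begin{equation}\label{kak}
\int\Big(\sum c_P1_P\Big)^{3/2}\lessapprox\lambda^{1/2}\mu(\PP).
\end{equation}
We may work in one unit cube. For $\delta$-tubes, \eqref{kak} follows from \eqref{cap} and Khintchine's inequality, since $|\varphi_{v,y}|\gtrsim1$ on a fixed portion of $T_{v,y}$.

In general, spread the mass of $P$ uniformly over the lines with parameters in $(v_P+E_P)\times(y_P+E_P)$, and discretize at a scale $\delta=R^{-C}$. The resulting density dominates $\sum c_P1_P$. A test set $(v_0+E)\times(y_0+E)$ receives a fraction $O(|E|^2/|E+E_P|^2)$ of the mass of $P$. It receives nothing unless $P\prec W$, where $W$ has centre $(v_0,y_0)$ and body $C(E+E_P)$. Up to bounded dilation, there are $O(n)$ ellipses containing $E$ with area $\sim n|E|$. So the test set has mass
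\[
\lesssim\sum_{n\text{ dyadic}}n\cdot\lambda n|E|\cdot n^{-2}\lessapprox\lambda|E|,
\]
and \eqref{kak} follows from the case of tubes.

Now repeatedly choose $U$ that maximizes $\mu\{P\prec U\}/|U|^{1+\eta}$ among the remaining $P$, up to a factor $2$, and remove that group. Stop when the supremum has dropped by a large fixed power of $R$; the remainder is then negligible compared with the first group. Sort the groups into $O(\log^3R)$ classes by the dyadic size of the supremum and the dimensions of $E_U$. Each class satisfies \eqref{f1} and \eqref{f2}. Apply \eqref{kak} to the class with the largest $L^{3/2}$ norm.
\end{proof}

Next we record the reverse square function estimate contained in Theorem \ref{packet}. The same selection turns \eqref{cap} into
\[
\int_{[0,1]^3}\Big|\sum d_{v,y}\varphi_{v,y}\Big|^3\lessapprox\int\Big(\sum|d_{v,y}|^21_{T_{v,y}}\Big)^{3/2},\qquad\delta\ge R^{-C};
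\]
this step is carried out in \cite[Section 4]{O2}. Let $\vartheta$ run over the $\delta$-squares of a bounded set. Let $\widehat G_\vartheta$ be supported within $C\delta^2$ of the part of the paraboloid over $C\vartheta$. Localize $\sum G_\vartheta$ to a $\delta^{-2}$-cube by a band-limited bump. Slice its spectrum into vertical translates of the paraboloid, and expand each slice in packets. A coefficient is the pairing of the localized function with a packet. Its square is therefore bounded, on the corresponding tube, by $O(1)$ terms $|G_\vartheta|^2*w_{\vartheta^*}$, where $G_\vartheta$ now includes the bump and $\vartheta^*$ is the dual tube. Apply \eqref{avg} and sum over the cubes to obtain
\begin{equation}\label{rsf}
\Big\|\sum G_\vartheta\Big\|_3\lessapprox\Big\|\Big(\sum|G_\vartheta|^2\Big)^{1/2}\Big\|_3 .
\end{equation}

We need a version for parabolic arcs with arbitrary orientations and curvatures of either sign.

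\begin{lemma}\label{arcs}
Let $R^{-C}\le\delta\le1$. For each $j$, let $e_j,n_j$ be an orthonormal basis of $\R^2$, and let $|v_j|\lesssim1$ and $|k_j|\sim1$. Let $I_{j,\theta}$ be intervals of length $O(\delta)$ in a bounded set, such that for each $j$ at most $M$ of them meet any interval of length $\delta$. Suppose that $G_j=\sum_\theta G_{j,\theta}$, where $\widehat G_{j,\theta}$ is supported in a translate, depending only on $j$, of
\[
\big\{(\zeta,\omega):\ \zeta=se_j+un_j,\ |s|\lesssim\delta,\ u\in I_{j,\theta},\ |\omega+v_j\cdot\zeta+\tfrac12k_ju^2|\lesssim\delta^2\big\}.
\]
Then $\|\sum_j|G_j|^2\|_{3/2}\lessapprox M\|\sum_{j,\theta}|G_{j,\theta}|^2\|_{3/2}$.
\end{lemma}

\begin{proof}
Complex conjugation preserves $v_j$ and changes the sign of $k_j$, so we may assume $k_j>0$. By Cauchy--Schwarz we may assume $M\lesssim1$. Let $K_0\sim R^\eta$. At a cost of $K_0^C$, we may assume that $|k_j-k|\le K_0^{-2}$ for a fixed $k$.

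We iterate as in Pramanik--Seeger \cite{PS}. For each $j$, arrange the $\theta$ in nested groups of $u$-length $K_0^i\delta$. Consider a group of length $K_0\delta'$ centred at $u_0$, and put $v=v_j+k_ju_0n_j$. After a translation, its spectrum satisfies $\omega=-v\cdot\zeta-\frac k2|\zeta|^2+O(\delta'^2)$. A further modulation thus moves it into the $C\delta'^2$-neighbourhood of the paraboloid $\omega=-\frac k2|\xi|^2$, near $\xi=v/k$. Each $\delta'$-cap then meets $O(1)$ of its subgroups.

Add all these modulated groups, for all $j$, with random signs. Apply \eqref{rsf} and use Khintchine's inequality on both sides. This bounds the square function at length $K_0\delta'$ by the one at length $\delta'$, with a loss $\lessapprox1$. There are $O(1/\eta)$ such steps.
\end{proof}

\subsection{A trilinear estimate}
Our rescaled surfaces have no uniform $C^2$ bounds, so we need a variant of the Bennett--Carbery--Tao theorem \cite{BCT}. The induction below is in the spirit of \cite{Be}.

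\begin{lemma}\label{tri}
Let $\phi$ be any polynomial of bounded degree, and let $R^{-C}\le\nu\le1$ and $R^{-C}\le r,R_2\le R^C$. Let $X_1,X_2,X_3$ be subsets of a fixed bounded set, such that every triangle with one vertex in each has area at least $\nu$. If $f_{i,l}$ has velocities in $X_i$ and $F_{i,l}=\chi(t/R_2)\E f_{i,l}$, then
\[
\int\prod_{i=1}^3\Big(\sum_l|F_{i,l}|^2*w_r\Big)^{1/2}\lessapprox\nu^{-C}\prod_{i=1}^3\Big(\sum_l\|f_{i,l}\|_2^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $K_0\sim R^\eta$ be dyadic. At a cost of $(K_0/\nu)^C$, assume that $X_i$ lies in a square of side $\nu/K_0$. Change coordinates so that three chosen normals $(v_i,1)$, $v_i\in X_i$, become the coordinate vectors. Let $Z_i$ be the part of the graph whose velocities lie in the $i$th square. It is semialgebraic of bounded complexity, and its normals are within $C/K_0$ of the $i$th axis.

For dyadic $\rho$, partition $Z_i$ into the connected components $A$ of its intersections with dyadic cubes of side $1/\rho$. There are $O(1)$ components per cube, and each has intrinsic diameter $O(1/\rho)$; see \cite[Ch.~4]{YC}. So $A$ has thickness $O(1/(K_0\rho))$ in the $i$th direction. Let $F_{i,l,A}$ be the corresponding part of $F_{i,l}$, and put
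\[
u_{i,\rho}=\sum_{l,A}|F_{i,l,A}|^2*w_\rho,\qquad I(\rho)=\int(u_{1,\rho}u_{2,\rho}u_{3,\rho})^{1/2}.
\]
By local orthogonality, the integral in the lemma is at most $\nu^{-C}I(\rho)$ with $\rho\sim r$.

Suppose that $K_0\rho\le\nu^CR_2$. Then $u_{i,\rho}$ is dominated by the same sum with $w_\rho$ replaced by the weight of a $\rho\times\rho\times K_0\rho$ box along the $i$th axis. On each $K_0\rho$-cube, this majorant is essentially independent of the $i$th variable. The Loomis--Whitney inequality and local orthogonality give $I(\rho)\lesssim I(K_0\rho)$.

After $O(1/\eta)$ steps we have $\rho\ge\nu^CR_2/K_0$. Then Young's inequality and Plancherel's theorem give $\|u_{i,\rho}\|_{3/2}\lesssim\rho^{-1}\|u_{i,\rho}\|_1\lesssim(K_0/\nu)^C\sum_l\|f_{i,l}\|_2^2$. H\"older's inequality finishes the proof.
\end{proof}

If the spectra have diameter at most $R^C$, the lemma also holds without $w_r$: take $r$ to be a large negative power of $R$.

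\subsection{Reduction to a regular Legendre transform}
Fix a small $\varepsilon>0$, and let $K\sim R^\varepsilon$ be dyadic. Theorem \ref{L3} will follow from the next proposition by induction on the area of the set of velocities.

\begin{proposition}\label{key}
Let $\psi$ be a regular algebraic function of bounded degree, with $\nabla\phi(\nabla\psi(v))=v$ for a polynomial $\phi$ of bounded degree. Suppose that $\kappa=|\det D^2\psi(0)|\ge R^{-C}$ and $R_1\le R^C$. Let $f$ be supported in $\nabla\psi([-2,2]^2)$, with $\kappa^{1/2}\|f\|_3^3=1$. Let $\mathcal B(\alpha)$ be such that
\[
\int_{\Sl_{R_1}}|\E g|^3\le\mathcal B(\alpha)\,\kappa^{1/2}\|g\|_3^3
\]
whenever $|g|\le|f|$ and the velocities of $g$ lie in a convex set of area at most $C\alpha$. Then
\[
\int_{\Sl_{R_1}}|\E f|^3\lessapprox K^C+\sum_{j=0}^{J}\alpha_j^{-\varepsilon}\mathcal B(\alpha_j),
\qquad\alpha_j=K^{-\varepsilon^{2(J+1-j)}},\quad J=\lceil C/\varepsilon\rceil .
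\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{L3}]
Let $\mathcal A(m)$ be the best constant in \eqref{aff} for those $f$ whose velocities lie in a convex set of area at most $m$. If the velocities lie in any set of area $O(R^{-4})$, then the support of $f$ has area $O(R^{-1})$, by B\'ezout's theorem. In that case Hausdorff--Young gives \eqref{aff} with constant $O(1)$.

Otherwise, map the convex set affinely into $[0,1]^2$, with Jacobian comparable to the reciprocal of its area. The three polynomials $v=\nabla\phi(\xi)$ and $\psi=v\cdot\xi-\phi(\xi)$ satisfy an algebraic relation of bounded degree. So Lemma \ref{charts} applies to the local Legendre transforms $\psi(v)$, for which $\xi=\nabla\psi(v)$ and $\Delta=1/\det D^2\psi$. After discarding small sets as above, we may fix one chart and one branch $\psi$. All normalizing maps below then have norm between $R^{-C}$ and $R^C$.

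Write $f_I$ for the part of $f$ with velocity in the chart over an $s$-interval $I$. Let $K_0\sim R^\eta$, and split $I$ into $K_0$ equal subintervals. As in \cite{BG,LV},
\[
|\E f_I|\lesssim\max_{I'}|\E f_{I'}|+K_0^C\max_{I_1,I_2,I_3}|\E f_{I_1}\E f_{I_2}\E f_{I_3}|^{1/3},
\]
where the $I_i$ are pairwise non-adjacent. Suppose that $|I|\ge CK_0\rho_0$. After an affine map, the velocities of $f_I$ lie within $O((\rho_0/|I|)^2)$ of a unit arc of curvature $\sim1$. So Lemma \ref{tri} applies with $\nu\sim K_0^{-3}$. In these coordinates the support of $f_I$ has area $O(1/|\Delta|)$, and hence $\|f_I\|_2^3\lesssim\int|f_I|^3|\Delta|^{-1/2}$. Iterating $O(1/\eta)$ times, we obtain
\[
\int_{\Sl_R}|\E f|^3\lessapprox\int|f|^3|\Delta|^{-1/2}+\sum_{|I|\sim\rho_0}\int_{\Sl_R}|\E f_I|^3 .
\]
By Lemma \ref{geom}(a), each remaining term rescales to the setting of Proposition \ref{key}, with $\mathcal B(\alpha)\lesssim\mathcal A(C\alpha m)$. Therefore
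\[
\mathcal A(m)\lessapprox K^C+\sum_{j=0}^J\alpha_j^{-\varepsilon}\mathcal A(C\alpha_jm).
\]
Starting from $m\sim1$, we reach $m\le R^{-4}$ after $O_\varepsilon(1)$ iterations. Along each branch, the product of the factors $\alpha_j^{-\varepsilon}$ is $O(R^{5\varepsilon})$. Thus $\mathcal A(m)\lessapprox R^{C\varepsilon}$, and $\varepsilon$ is arbitrary.
\end{proof}

\subsection{Cells and narrow sets}
We now prove Proposition \ref{key}. Write $H=D^2\psi$ and $\xi(v)=\nabla\psi(v)$. The map $\xi$ is injective, and $\|f\|_2\lesssim1$ by H\"older's inequality. Define
\[
\|u\|_v=|H(v)u|+\kappa^{1/2}|u|,
\]
and let $\|\cdot\|_v^*$ be the dual norm. In an eigenbasis of $H(v)$ we have $|\psi_{11}|\sim1$ and $|\psi_{22}|\sim\kappa$, so $\|u\|_v\sim|u_1|+\kappa^{1/2}|u_2|$. As $\det H$ is a unit, its gradient is $O(\kappa)$, which gives $\psi_{122},\psi_{222}=O(\kappa)$ at $v$. Consequently
\begin{equation}\label{sc}
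|D^3\psi[u,u',u'']|\lesssim\kappa^{-1/2}\|u\|_v\|u'\|_v\|u''\|_v,\qquad|(\partial_eH)e|\lesssim\|e\|_v\quad(|e|=1).
\end{equation}

Put $T_0=K^{100}/\kappa$ and $R_2=\max\{R_1,T_0\}$, and let $T=K^jT_0\le R_2$. Consider a $\|\cdot\|_v$-ball of radius $O(T^{-1/2})$ about $v$. By \eqref{sc}, the norms at its points are comparable, and $H$ varies on it by $O(K^{-50})$ as a bilinear form for $\|\cdot\|_v$. So $\xi$ maps this ball onto a set comparable to a $\|\cdot\|_v^*$-ball of the same radius. On that set,
\begin{equation}\label{quad}
\phi(\xi+\zeta)=\phi(\xi)+\nabla\phi(\xi)\cdot\zeta+\tfrac12H(v)^{-1}\zeta\cdot\zeta+O(K^{-50}T^{-1}).
\end{equation}

For each such $T$, choose a maximal $T^{-1/2}$-separated set of centres $v_\tau$. Build nested partitions of $[-2,2]^2$ into \emph{cells} $\tau$, by assigning each point or finer cell to a nearby centre. Let $E_\tau$ be a centred rectangle comparable to $\{\|u\|_{v_\tau}\le T^{-1/2}\}$. Then $\tau\subset v_\tau+CE_\tau$, and these sets have bounded overlap and diameter $O(K^{-50})$. Put
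\[
F_\tau=\chi(t/R_2)\E(f1_{\xi(\tau)}),\qquad\mathcal S(T)=\int\Big(\sum_\tau|F_\tau|^2\Big)^{3/2}.
\]
By \eqref{quad}, $F_\tau$ is locally constant on translates of the plank $\tau^*$ with velocity $v_\tau$ and body $E_\tau$.

We will prove that, for $K^{-1/10}\le\alpha\ll1$,
\begin{align}
\int_{\Sl_{R_1}}|\E f|^3&\lessapprox\mathcal B(\alpha)+K^C+\alpha^{-C}\mathcal S(T_0),\label{s0}\\
\mathcal S(T)&\lessapprox\mathcal B(\alpha)+K^C+\alpha^{-C}\mathcal S(KT)&&\text{if }KT\le R_2,\label{s1}\\
\mathcal S(T)&\lessapprox K^C&&\text{if }KT>R_2.\label{s2}
\end{align}
Use \eqref{s0} with $\alpha_0$, then \eqref{s1} with $\alpha_1,\alpha_2,\dots$, and finally \eqref{s2}. Since $(\alpha_0\cdots\alpha_{j-1})^{-C}\le\alpha_j^{-\varepsilon}$, this proves Proposition \ref{key}. Note that $R_2=R_1$ whenever \eqref{s1} is used.

The sets that we pass to the induction resemble the bad lines of Guo--Oh \cite{GO}. There are two Lipschitz semialgebraic line fields $e_\pm(v)$ such that, for unit vectors $e$,
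\begin{equation}\label{null}
|H(v)e\cdot e|\gtrsim\min_\pm\angle(e,e_\pm(v))^2 .
\end{equation}
If $\det H<0$, take the null lines. They are Lipschitz because the eigenvalues are separated and their moduli have Lipschitz logarithms. If $\det H>0$ and $\kappa$ is small, take the eigenline of the small eigenvalue twice. In the remaining case any constant fields will do.

\begin{lemma}\label{narrow}
There is a family of \emph{narrow} sets with overlap $O(\log R)$, each contained in a rectangle of area $O(\alpha)$ and bounded length, with the following property. Every disc of radius $O(\alpha)$ is covered by $O(1)$ narrow sets, and so is every set
\[
\mathcal N(\ell)=\{v:\ \operatorname{dist}(v,\ell)\lesssim\alpha^2,\ \min_\pm\angle(\ell,e_\pm(v))\lesssim\alpha\},\qquad\ell\text{ a line}.
\]
\end{lemma}

\begin{proof}
Include the squares of an $\alpha$-grid. Fix a sign and a dyadic $a\ge\alpha$. Consider the segments of length between $a$ and $2a$ that make an angle at most $C\alpha$ with the chosen field at each of their points. Call their $Ca\alpha$-neighbourhoods sleeves. By the Lipschitz property, two sleeves that meet have directions within $O(\alpha)$.

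Take a maximal disjoint family of sleeves. For each member, include the union of all sleeves that meet it. This union lies in an $O(a)\times O(a\alpha)$ rectangle. If it contains $v$, then the chosen sleeve lies in such a rectangle centred at $v$ and parallel to the field at $v$. By comparing areas, these unions have bounded overlap.

Finally, $\mathcal N(\ell)$ is within $O(\alpha^2)$ of the part of $\ell$ that makes an angle at most $C\alpha$ with one of the fields. By semialgebraicity, that part is a union of $O(1)$ segments.
\end{proof}

\subsection{The first step: proof of \eqref{s0}}
We adapt the broad--narrow argument of \cite{BG}. The role of transversality to the null lines is as in \cite{DW}. For a square $q$, let $F_q$ be the sum of the $F_\tau$ at scale $T_0$ with $v_\tau\in q$.

Use a dyadic grid of squares of side $\sim\alpha^{20}$. Call two squares, with centres $v_1$ and $v_2$, a \emph{good pair} if
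\[
|H(v_i)(v_2-v_1)\cdot(v_2-v_1)|\ge\alpha^4\qquad\text{for $i=1$ or $i=2$}.
\]
Suppose that a family of squares contains no good pair, and let $v_1$ be one of its centres. By \eqref{null}, every other centre is either within $\alpha$ of $v_1$ or in $\mathcal N(\ell_\pm)$, where $\ell_\pm$ is the line through $v_1$ in direction $e_\pm(v_1)$. So all the centres lie in $O(1)$ narrow sets.

At each point $z$, apply this to the squares with $|F_q(z)|\ge C^{-1}\alpha^{40}|\sum_qF_q(z)|$. By inclusion--exclusion,
\[
\Big|\sum_qF_q\Big|^3\lesssim\sum_Y\Big|\sum_{\text{centre of }q\in Y}F_q\Big|^3+\alpha^{-C}\sum_{\text{good pairs}}|F_{q_1}F_{q_2}|^{3/2},
\]
where $Y$ runs over the intersections of $O(1)$ narrow sets. These have overlap $\lessapprox1$, so the first sum has integral $\lessapprox\mathcal B(\alpha)$ over $\Sl_{R_1}$.

Fix a good pair. Let $K^{-50}\le\delta\le\alpha^{20}$ and $r=(\kappa\delta)^{-1}$. Let $G_i$ be a sum of cells from $q_i$, and suppose that all these cells lie within $C\delta$ of a line $\ell$. We claim that, for every ball $B$ of radius $r$ and every $z\in B$,
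\begin{equation}\label{bil}
\int_B|G_1G_2|^2\lesssim\alpha^{-C}|B|\prod_{i=1}^2(|G_i|^2*w_r)(z).
\end{equation}

We may assume that $\ell$ passes within $C\alpha^{20}$ of $v_1$ and $v_2$, and that the pair is good at $v_2$. The direction $e$ of $\ell$ then satisfies $\|e\|_{v_2}^2\gtrsim|H(v_2)e\cdot e|\gtrsim\alpha^4$. By the second bound in \eqref{sc} and Gronwall's inequality, also $\|e\|_{v_1}^2\gtrsim\alpha^4$. Hence $|H(v_i)e|\gtrsim\|e\|^2_{v_i}\gtrsim\alpha^4$ for both $i$.

Near $v_i$, the curve $\Gamma(\xi(\ell))$ has tangent close to $t_i=(H(v_i)e,-v_i\cdot H(v_i)e)$. We have $(v_1,1)\cdot t_1=0$ and $|(v_1,1)\cdot t_2|\gtrsim\alpha^4$. So $|t_1\wedge t_2|\gtrsim\alpha^8$, and this persists in the $\alpha^{15}$-neighbourhoods of $v_1$ and $v_2$.

Let $n$ be the unit vector in direction $H(v_i)e$. Near $v_i$, the level curves of $n\cdot\xi(v)$ cross $\ell$ at an angle $\gtrsim\alpha^4$. Along them, $\Gamma(\xi(v))$ moves with speed $O(\kappa/|Hn|)=O(\alpha^{-4}\kappa)$. Therefore the spectrum of $G_i$ lies within $C\alpha^{-8}/r$ of an arc of $\Gamma(\xi(\ell))$. Since the two arcs are transverse, any translates of these neighbourhoods, one of them reflected, meet in measure $O(\alpha^{-C}r^{-3})$. Localization to $B$, Plancherel's theorem and Cauchy--Schwarz give \eqref{bil}.

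Now take $\delta=K^{-50}$ and $r=K^{50}/\kappa$. Fix an $r$-ball $B$ with centre $z$. For each $\delta$-square $q\subset q_1\cup q_2$ put
\[
m_q=\sum_{v_\tau\in q}(|F_\tau|^2*w_r)(z),\qquad m=\sum_qm_q .
\]
Each $r^{-1}$-ball meets $O(1)$ of the spectra of the $F_\tau$, so local orthogonality applies. Use \eqref{bil}, with $\alpha^{20}$ in place of $\delta$, on smaller balls covering $B$. For arbitrary sums $G_i$ of the $F_q$, $q\subset q_i$, this gives
\begin{equation}\label{crude}
\int_B|G_1G_2|^2\lesssim\alpha^{-C}\delta^{-6}|B|\prod_{i=1}^2\sum_{q\text{ occurring in }G_i}m_q .
\end{equation}

Call $q$ significant if $m_q\ge\delta^8m$. By \eqref{crude}, the terms of $F_{q_1}F_{q_2}$ that involve the sum over the other squares contribute $O(\alpha^{-C}|B|m^2)$ to the square of the $L^2(B)$ norm. If the significant squares lie within $C\delta$ of a line, then \eqref{bil} gives the same bound for the remaining term. In this case
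\[
\int_B|F_{q_1}F_{q_2}|^{3/2}\lesssim\alpha^{-C}|B|m^{3/2},
\]
and the sum over such balls is $O(\alpha^{-C}\mathcal S(T_0))$.

Otherwise, three significant squares $q,q',q''$ satisfy the hypothesis of Lemma \ref{tri} with $\nu\sim\delta^2$. By \eqref{crude}, the integral is at most $K^C|B|(m_qm_{q'}m_{q''})^{1/2}$. By Lemma \ref{tri}, the sum over these balls is $\lessapprox K^C$. This proves \eqref{s0}.

\subsection{Passage between scales: proof of \eqref{s1} and \eqref{s2}}
For each cell $\tau$ at scale $T$, tile $\R^3$ by translates $P$ of $\tau^*$, and put $c_P=\sup_P|F_\tau|^2$. Then
\[
|F_\tau|^2\le\sum_Pc_P1_P\lesssim|F_\tau|^2*w_{\tau^*}.
\]
Group these planks into translates $Q$ of the $K$-fold dilate of $\tau^*$, and call $(\tau,Q)$ a \emph{block}. Tile $\R^3$ by cubes of side $KT$, and assign each block to the cube containing its centre.

Apply Lemma \ref{factor} to the planks $P$ assigned to each cube. The numbers $\lambda,a,b$ depend on the cube, and
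\begin{equation}\label{sum}
\mathcal S(T)\lesssim R^{C\eta}\sum_U\lambda^{3/2}|U| .
\end{equation}
We shall use the following consequence of \eqref{f1} and H\"older's inequality. Suppose that $\PP_U'\subset\PP_U$ carries a fixed fraction of the mass. If the functions $u_P\ge0$ are supported in $CU$ and have integral $|P|$, then
\begin{equation}\label{low}
\lambda^{3/2}|U|\lesssim\int\Big(\sum_{P\in\PP'_U}c_Pu_P\Big)^{3/2}.
\end{equation}

\emph{The last scale.} Let $\mu_{U,\tau}$ be the mass of the members of $\PP_U$ with cell $\tau$. Only $O(|E_U|/|E_\tau|)$ cells occur, so
\[
\lambda^{3/2}|U|\lesssim\sum_\tau\mu_{U,\tau}^{3/2}\,(T^3|E_\tau|)^{-1/2}.
\]
Moreover,
\[
\sum_U\mu_{U,\tau}\lesssim\|F_\tau\|_2^2\lesssim R_2(\kappa|E_\tau|)^{1/3}\|f1_{\xi(\tau)}\|_3^2 .
\]
So the sum in \eqref{sum} is $O((R_2/T)^{3/2})$. This proves \eqref{s2}. From now on, $KT\le R_2$.

\emph{Narrow planks.} Call $U$ narrow if a fixed fraction of the mass of $\PP_U$ has velocities in one narrow set $Y$. This is the case if $a\le\alpha$. By \eqref{low} with $u_P=1_P$, then \eqref{avg} and Khintchine's inequality, the narrow planks contribute
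\[
\lessapprox\sum_Y\int\Big(\sum_{v_\tau\in Y}|F_\tau|^2\Big)^{3/2}\lessapprox\mathcal B(\alpha)
\]
to the sum in \eqref{sum}. We may thus restrict attention to cubes with $a\ge\alpha$.

\emph{Transverse cubes.} In a given cube, call a velocity square of side $K^{-6}$ \emph{heavy} if the $P$ with velocity in it have mass at least $K^{-30}\lambda T^3$. Suppose that the heavy squares do not lie within $CK^{-6}$ of a line. Then three of them, $q_1,q_2,q_3$, satisfy the hypothesis of Lemma \ref{tri} with $\nu\sim K^{-12}$. By \eqref{f2}, the cube contributes at most
\[
R^{C\eta}K^3\lambda^{3/2}T^3\lesssim R^{C\eta}K^C\int_{\text{cube}}\prod_{i=1}^3\Big(\sum_{v_\tau\in q_i}|F_\tau|^2*w_{KT}\Big)^{1/2}.
\]
By Lemma \ref{tri}, all such cubes together contribute $\lessapprox R^{C\eta}K^C$.

\emph{One direction for each block.} In each remaining cube, the heavy squares lie in a strip $\Sigma$ of width $CK^{-6}$. Let $e_U$ be the direction of the long axis of $E_U$. Call $U$ \emph{parallel} if $b\le K^{-4}$ and $e_U$ is within $K^{-2}$ of the direction of $\Sigma$.

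Suppose that $U$ is not parallel. Let $E'$ be the intersection of $E_U$ with a centred translate of $C\Sigma$. Then $|E'|\lesssim K^{-2}|E_U|$. The members of $\PP_U$ with velocity in $\Sigma$ can be distributed among $O(|E_U|/|E'|)$ planks with body $CE'$. By \eqref{f2}, they carry a fraction $O(K^{-2\eta})$ of the mass. So at least half the mass of $\PP_U$ lies in squares that are not heavy. The total mass in those squares is $O(K^{-18}\lambda T^3)$. Hence
\begin{equation}\label{few}
\#\{U\text{ not parallel}\}\lesssim K^{-18}(ab)^{-1}.
\end{equation}
In particular, we may assume $b\le K^{-4}$, since otherwise there are no planks $U$ at all.

Let $U,U'$ be two planks that are not parallel, with $\angle(e_U,e_{U'})\ge K^{-2}$. Consider the $P\in\PP_U$ that share their block with a member of $\PP_{U'}$. Their bodies lie in $E_U\cap E_{U'}$, and their velocities lie in a translate of $2(E_U\cap E_{U'})$. Their positions $y_P$ lie in a translate of $CT(E_U\cap KE_{U'})$. So they all satisfy $P\prec W$ for one plank $W$ of volume $O(K^3b^2T^3)$. By \eqref{f2} and \eqref{few}, their total mass, summed over all $U'$, is
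\[
O\big(R^{C\eta}K^{-15}\lambda(b/a)T^3\big).
\]
As $a\ge K^{-1/10}$, this is less than $\mu(\PP_U)/4$ when $\eta$ is small. Remove these $P$.

Remove also from each $\PP_U$ the $P$ with $|H(v_P)e_U\cdot e_U|\le\alpha^2$. By \eqref{null}, their velocities lie in $\mathcal N(\ell)$, where $\ell$ is the long axis of $v_U+E_U$. If they carry a quarter of the mass, then $U$ is narrow and has already been treated. Otherwise the surviving group $\PP_U'$ carries at least half the mass.

We treat the parallel planks and the others separately. Within either class, every block $(\tau,Q)$ that contains a surviving $P$ can be given a unit vector $e=e(\tau,Q)$ such that
\begin{equation}\label{dir}
|H(v_\tau)e\cdot e|\ge\alpha^2,\qquad\angle(e,e_U)\le2K^{-2}\ \text{ whenever $\PP_U'$ has a member in the block}.
\end{equation}

\emph{Freezing one variable.} Put $r=(T/\kappa)^{1/2}$ and $l=K^2\alpha r$. For $P\in\PP'_U$ with cell $\tau$, the width of $TE_\tau$ perpendicular to $e_U$ is $\sim r\|e_U\|_{v_\tau}\gtrsim\alpha r$. Hence $\alpha r\lesssim bT$. Also $l\le aT$, because $r\le K^{-50}T$. By \eqref{dir}, all translates $P+(se,0)$ with $|s|\le l$ lie in $CU$. So we may use \eqref{low} with $u_P$ equal to the average of their indicators.

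Choose $\varphi_Q$ with $|\varphi_Q|\ge1$ on $Q$, with spectrum in the box dual to $Q$, and with $\sum_Q|\varphi_Q|^2\lesssim1$ for each $\tau$. Let $\mathcal M_e$ be convolution along $(e,0)$ with the kernel $l^{-1}(1+|s|/l)^{-100}$. Let $\Pi_i$, $i\in\mathbb Z$, be the multipliers of a smooth partition of unity in $\xi\cdot e$ at scale $1/l$. Local orthogonality and Bessel's inequality in one variable give
\[
\mathcal M_e|G|^2\lesssim\sum_i\mathcal M_e|\Pi_iG|^2,\qquad\sum_i|\Pi_iG|^2\lesssim\mathcal M_e|G|^2 .
\]
Our functions are band-limited, so \eqref{avg} also removes $\mathcal M_e$. Summing \eqref{low} over the class, we obtain
\begin{equation}\label{sl}
\sum_U\lambda^{3/2}|U|\lesssim\Big\|\sum_{\tau,Q}\big(\mathcal M_e|\varphi_QF_\tau|^2\big)*w_{\tau^*}\Big\|_{3/2}^{3/2}
\lessapprox\Big\|\sum_{\tau,Q,i}|\Pi_i(\varphi_QF_\tau)|^2\Big\|_{3/2}^{3/2}.
\end{equation}

Fix $(\tau,Q,i)$, and let $n$ be a unit vector perpendicular to $e$. All norms below are taken at $v_\tau$. Put $k=H(v_\tau)^{-1}n\cdot n=H(v_\tau)e\cdot e/\det H(v_\tau)$. By \eqref{dir},
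\begin{equation}\label{kk}
\alpha^2\kappa^{-1}\lesssim|k|\lesssim(\|n\|^*)^2\lesssim\kappa^{-1}.
\end{equation}
The spectrum of $\varphi_QF_\tau$ is within $O(1/(KT))$ of the surface, in the vertical direction. Let $\xi_0$ be a spatial frequency of $\Pi_i(\varphi_QF_\tau)$. Any other one has the form $\xi_0+se+un$, where $|s|\lesssim1/l$. Thus
\[
\|se\|^*\lesssim K^{-1}T^{-1/2},\qquad\|un\|^*\lesssim T^{-1/2}.
\]
By \eqref{quad},
\[
\phi(\xi_0+se+un)=\phi(\xi_0)+\nabla\phi(\xi_0)\cdot(se+un)+\tfrac12ku^2+O(1/(KT)).
\]
Moreover, $|k|s^2\lesssim1/(KT)$ and $|ku|\lesssim1$.

Write $F_\tau=\sum_{\theta\subset\tau}F_\theta$, with $\theta$ at scale $KT$. The frequencies of $\varphi_QF_\theta$ lie within $C(KT)^{-1/2}$ of $\xi(v_\theta)$ in the norm $\|\cdot\|^*$. By \eqref{kk}, each $\Pi_i(\varphi_QF_\theta)$ occupies a $u$-interval of length $O((|k|KT)^{-1/2})$. An interval of that length meets $O(1/\alpha)$ of them.

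Sort the blocks by the dyadic size of $|k|$, and dilate frequency space by that size. We are then in the setting of Lemma \ref{arcs}, with $\delta^2\sim|k|/(KT)$ and $M\lesssim1/\alpha$. Therefore
\begin{align*}
\Big\|\sum_{\tau,Q,i}|\Pi_i(\varphi_QF_\tau)|^2\Big\|_{3/2}
&\lessapprox\alpha^{-1}\Big\|\sum_{\tau,Q,i}\sum_{\theta\subset\tau}|\Pi_i(\varphi_QF_\theta)|^2\Big\|_{3/2}\\
&\lesssim\alpha^{-1}\Big\|\sum_{\tau,Q}\sum_{\theta\subset\tau}\mathcal M_e|\varphi_QF_\theta|^2\Big\|_{3/2}
\lessapprox\alpha^{-1}\Big\|\sum_\theta|F_\theta|^2\Big\|_{3/2}.
\end{align*}
By \eqref{sl}, each of the two classes contributes $\lessapprox\alpha^{-C}\mathcal S(KT)$ to the sum in \eqref{sum}. Since $\eta$ is arbitrary, \eqref{s1} follows. This completes the proof of Proposition \ref{key}, and with it the proofs of Theorems \ref{L3}, \ref{main} and \ref{const}. \qed

\begin{thebibliography}{99}
\bibitem{BOS} J.-G. Bak, D. Oberlin, A. Seeger, Restriction of Fourier transforms to curves and related oscillatory integrals, Amer. J. Math. 131 (2009).
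\bibitem{Be} I. Bejenaru, The multilinear restriction estimate: a short proof and a refinement, Math. Res. Lett. 24 (2017).
\bibitem{BCT} J. Bennett, A. Carbery, T. Tao, On the multilinear restriction and Kakeya conjectures, Acta Math. 196 (2006).
\bibitem{Bo} J. Bourgain, Besicovitch type maximal operators and applications to Fourier analysis, Geom. Funct. Anal. 1 (1991).
\bibitem{BG} J. Bourgain, L. Guth, Bounds on oscillatory integral operators based on multilinear estimates, Geom. Funct. Anal. 21 (2011).
\bibitem{BMV} S. Buschenhenke, D. M\"uller, A. Vargas, A Fourier restriction theorem for a two-dimensional surface of finite type, Anal. PDE 10 (2017).
\bibitem{CKZ} A. Carbery, C. Kenig, S. Ziesler, Restriction for homogeneous polynomial surfaces in $\R^3$, Trans. Amer. Math. Soc. 365 (2013).
\bibitem{DW} C. Demeter, S. Wu, Restriction and decoupling estimates for the hyperbolic paraboloid in $\R^3$, arXiv:2505.09037.
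\bibitem{Dr} S. Drury, Restrictions of Fourier transforms to curves, Ann. Inst. Fourier 35 (1985).
\bibitem{Fe} C. Fefferman, Inequalities for strongly singular convolution operators, Acta Math. 124 (1970).
\bibitem{GLX} S. Guo, D. Liu, Y. Xi, Restriction estimates for surfaces with negative curvature in $\R^3$, arXiv:2606.16766.
\bibitem{GO} S. Guo, C. Oh, A restriction estimate for surfaces with negative Gaussian curvatures, Peking Math. J. 7 (2024).
\bibitem{Gu} L. Guth, A restriction estimate using polynomial partitioning, J. Amer. Math. Soc. 29 (2016).
\bibitem{GWZ} L. Guth, H. Wang, J. Zahl, A streamlined proof of the Kakeya set conjecture in $\R^3$, arXiv:2601.14411.
\bibitem{Ha} W. Hayman, \emph{Multivalent Functions}, 2nd ed., Cambridge University Press, 1994.
\bibitem{IM} I. Ikromov, D. M\"uller, \emph{Fourier Restriction for Hypersurfaces in Three Dimensions and Newton Polyhedra}, Princeton University Press, 2016.
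\bibitem{Ji} K. Jin, Fourier restriction to hyperbolic rectangles and an application, arXiv:2608.09871.
\bibitem{LV} S. Lee, A. Vargas, On the cone multiplier in $\R^3$, J. Funct. Anal. 263 (2012).
\bibitem{Li} J. Li, $L^2$ affine Fourier restriction theorems for smooth surfaces in $\R^3$, arXiv:2210.15015.
\bibitem{LWW} W. Li, H. Wang, H. Wang, Stability of Fourier restriction for a class of finite type surfaces in $\R^3$, arXiv:2610.31389.
\bibitem{LMZ} Z. Li, C. Miao, J. Zheng, A restriction estimate for a certain surface of finite type in $\R^3$, arXiv:2003.00408.
\bibitem{LT} J. Lindenstrauss, L. Tzafriri, \emph{Classical Banach Spaces II}, Springer, 1979.
\bibitem{O1} OpenAI, Elliptic capacity propagation and Fourier restriction to the sphere, preprint, September 2026, github.com/openai/math.
\bibitem{O2} OpenAI, Diagonal Fourier extension for positively curved surfaces in three dimensions, preprint, September 2026, github.com/openai/math.
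\bibitem{O3} OpenAI, The Kakeya maximal conjecture in three dimensions, preprint, September 2026, github.com/openai/math.
\bibitem{PS} M. Pramanik, A. Seeger, $L^p$ regularity of averages over curves and bounds for associated maximal operators, Amer. J. Math. 129 (2007).
\bibitem{SS} J. Schwend, B. Stovall, Fourier restriction above rectangles, Math. Ann. 381 (2021).
\bibitem{St} E. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.
\bibitem{Sto} B. Stovall, Linear and bilinear restriction to certain rotationally symmetric hypersurfaces, arXiv:1710.07683.
\bibitem{Ta99} T. Tao, The Bochner--Riesz conjecture implies the restriction conjecture, Duke Math. J. 96 (1999).
\bibitem{Ta03} T. Tao, A sharp bilinear restriction estimate for paraboloids, Geom. Funct. Anal. 13 (2003).
\bibitem{To} P. Tomas, A restriction theorem for the Fourier transform, Bull. Amer. Math. Soc. 81 (1975).
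\bibitem{Wa} H. Wang, A restriction estimate in $\R^3$ using brooms, Duke Math. J. 171 (2022).
\bibitem{WW} H. Wang, S. Wu, Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities, arXiv:2411.08871.
\bibitem{WZ} H. Wang, J. Zahl, Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions, arXiv:2502.17655.
\bibitem{JW} J. Wang, Restriction estimates for 2D surfaces of finite type 3 and applications to dispersive equations, arXiv:2511.10538.
\bibitem{Yo} Y. Yomdin, Analytic reparametrization of semi-algebraic sets, J. Complexity 24 (2008).
\bibitem{YC} Y. Yomdin, G. Comte, \emph{Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. 1834, Springer, 2004.
\bibitem{Zy} A. Zygmund, On Fourier coefficients and transforms of functions of two variables, Studia Math. 50 (1974).
\end{thebibliography}
\end{document}
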